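\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[margin=3cm,a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\TV}{\operatorname{TV}}

\title[Euler equations with large entropy variation]{Global entropy solutions of the Euler equations with arbitrarily large entropy variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the full one-dimensional Euler equations have global entropy solutions near every state of rest whose entropy is of bounded variation. The entropy profile may be arbitrarily large and may contain strong contact discontinuities. The gas may fill a closed tube, a circle or the whole line. The pressure and velocity stay uniformly close to their rest values, the local variation stays bounded for all time, and every large-time limit of the solution is free of shocks.
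\end{abstract}

\maketitle

\section{Introduction}
We study the Euler equations of gas dynamics in Lagrangian coordinates,
\begin{equation}\label{eq:euler}
\left\{\begin{aligned}
&v_t-u_x=0,\qquad u_t+p_x=0,\qquad \big(e+\tfrac12u^2\big)_t+(pu)_x=0,\\
&(p,u,s)(0,x)=(p_0,u_0,s_0)(x),
\end{aligned}\right.
\end{equation}
for $t>0$ and $x\in\Omega$. Here $\Omega$ is a circle, the real line, or a bounded interval closed by rigid walls, at which $u=0$. The gas is described by a smooth enthalpy $h(p,s)$, with $v=h_p$ and $e=h-pv$. We fix a pressure $\bar p$ and a compact interval $\Sigma$ containing the range of the entropy $s_0$, and assume
\begin{equation}\label{eq:gas}
h_s>0,\qquad h_{pp}<0,\qquad h_{ppp}>0\qquad\text{on }\{\bar p\}\times\Sigma .
\end{equation}
Thus the temperature is positive, the system is hyperbolic, and sound waves are genuinely nonlinear. Every polytropic gas with $\gamma>1$ satisfies \eqref{eq:gas}. Each triple $(\bar p,0,s_0(x))$ is a steady solution, called a \emph{state of rest}. We ask whether a small disturbance of it has a solution for all time.

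This question lies behind a familiar class of dispersive equations. For weak periodic sound waves over a weak entropy profile, geometric optics reduces \eqref{eq:euler} to two Burgers equations coupled by convolutions \cite{MR,MRS}. Under a reflection symmetry they become
\begin{equation}\label{eq:model}
a_t+\tfrac12(a^2)_x=(G*a)_x,
\end{equation}
where the even kernel $G$ is a rescaled copy of the entropy profile. M{\ae}hlen and Xue \cite{MX} studied \eqref{eq:model} for $G'\in L^1$. They showed that entropy solutions are global and obey one-sided H\"older bounds that do not deteriorate in time, and they deduced a height bound of order $\|a(0)\|_{L^2}^{2/3}$. In \eqref{eq:model} the entropy is weak and frozen. We obtain global solutions, and a height bound with the same exponent, for \eqref{eq:euler}, where it is neither.

\subsection{Outline of main results}
The results are stated in Section \ref{sec:main}. Theorem \ref{thm:main} gives global existence with no smallness condition on $s_0$. Theorem \ref{thm:lip} and Corollary \ref{cor:limit} show that the shocks die out.

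There are two obstacles. The first is reflection. A sound wave that meets an entropy jump splits in two, and the total size of the waves can grow by a fixed factor. In a tube this is repeated forever, so the usual interaction functional is of no use. We do not try to keep the variation small. Instead we cut $\Omega$ into pipes in which the entropy is nearly constant, and use that rarefactions spread while crossing a pipe. As in \cite{MX}, a one-sided bound and the $L^2$ norm together control the height. This is done in Section \ref{sec:height}, for the approximate solutions of Section \ref{sec:scheme}.

The second obstacle is absent from \eqref{eq:model}: shocks change the entropy profile. The energy bounds the time integral of the cubes of the shock strengths. But the \emph{variation} of the entropy left behind depends on how often shocks grow and shrink, and a short-lived shock creates variation while dissipating almost nothing. In Section \ref{sec:entropy} we measure, in a cubic sum over all time, the amount by which the wave density exceeds a fixed level. We bound this quantity by the dissipation plus a small multiple of itself. To carry the estimate across a strong contact discontinuity, we use that its two reflection coefficients have opposite signs.

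\subsection{Other results for large or periodic data}
Glimm's theorem \cite{Glimm} solves \eqref{eq:euler} on the line when the total variation is small. Liu \cite{Liu} and Temple \cite{Temple} allowed large variation for polytropic gases with $\gamma$ close to $1$. Perturbations of a single large Riemann solution have been treated under stability conditions on its waves \cite{Schochet,Lewicka}. Temple and Young \cite{TY96} allowed large variation and small amplitude on an arbitrarily long, but finite, time interval.

For periodic isentropic flow, Glimm and Lax \cite{GL} proved global existence and decay. For the full system, Qu and Xin \cite{QX15} obtained a lifespan of order $\e^{-2}$ when all the data, including the entropy, have variation $\e$ per period. In \cite{QX16} they solve the weakly nonlinear model globally and record the global problem for the full system as open.

Decay to rest cannot be expected. The model has shock-free periodic waves \cite{Pego}, and Temple and Young \cite{TY23} constructed time-periodic sound waves of \eqref{eq:euler} over generic entropy profiles of bounded variation. The computations of Vaynblat \cite{Vaynblat} and of Shefter and Rosales \cite{SR} suggest that general solutions lose their shocks and approach waves of this kind. We know of no earlier theorem giving global entropy solutions for all small disturbances of an arbitrary state of rest, on any of the three domains.

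Several of our tools are classical. The scheme is a form of front tracking with a simplified Riemann solver \cite{Bressan,BJ}, combined with a splitting in time as in \cite{MX}. The spreading of rarefactions goes back to \cite{GL,BC}, and the weight in \eqref{eq:width} is Lax's integrating factor \cite{Lax64}. That sound waves interact with each other only at third order is also central in \cite{TY96,QX15}.

\subsection{The entropy formulation}
\begin{definition}\label{def:sol}
A bounded function $(p,u,s)\in C([0,\infty),L^1_\loc(\Omega))$ is an \emph{entropy solution} of \eqref{eq:euler} if it takes the initial data, satisfies the three equations in distributions, and satisfies $s_t\geq0$. If $\Omega$ has walls, the first and third equations must also hold, with zero boundary flux, for test functions that do not vanish at the walls.
\end{definition}

\subsection{A partition of the entropy profile}\label{sec:partition}
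An \emph{$(\eta,d)$-partition} divides $\Omega$ into intervals with lengths in $[d,2d]$, in whose interiors $s_0$ has variation at most $\eta$. Suppose that $s_0\in BV(\Omega)$, or that $\Omega=\R$ and $s_0$ is periodic and locally of bounded variation. Then, for every $\eta>0$, such a partition exists for all small $d$. Indeed, finitely many cuts (per period) leave open intervals on which the variation is at most $\eta$, and these can be subdivided. Jumps at the points of the partition are not restricted.

\section{Main results}\label{sec:main}
We write $z=(p-\bar p,u)$ for the acoustic part of the solution, and $\TV(f;I)$ for the variation of $f$ on an interval $I$.

\begin{theorem}[Global existence]\label{thm:main}
Assume \eqref{eq:gas}. Let $s_0\in BV(\Omega)$, or let $\Omega=\R$ and $s_0$ be periodic and locally of bounded variation. For every $K\geq0$ there are $\e_0,C>0$ with the following property. If $0<\e\leq\e_0$ and $z_0=f_1+f_2$, where
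\begin{equation}\label{eq:data}
\operatorname{Lip}(f_1)\leq K,\qquad \TV(f_2;\Omega)\leq\e,\qquad \|z_0\|_{L^2}+\|z_0\|_{L^\infty}\leq\e,
\end{equation}
then \eqref{eq:euler} has a global entropy solution. For all $t\geq0$ and all bounded intervals $I\subset\Omega$,
\begin{gather}
\|z(t)\|_{L^2}\leq C\e,\qquad \|z(t)\|_{L^\infty}\leq C\e^{2/3},\qquad \TV(z(t);I)\leq C\big(|I|+\e^{2/3}\big),\label{eq:mainz}\\
\|s(t)-s_0\|_{L^\infty}\leq C\e,\qquad \TV(s(t)-s_0;I)\leq C\e(1+|I|).\label{eq:mains}
\end{gather}
\end{theorem}

Since $K$ is arbitrary, the data may have large variation in all three unknowns. The constants depend on $s_0$ only through $\Sigma$ and the length $d$ of a suitable partition. They are therefore uniform under small $BV$ perturbations of $s_0$, so the theorem expresses a nonlinear stability of every such state of rest. We do not discuss uniqueness.

The second result says that the solution is Lipschitz continuous in time up to an error that is integrable over all $t>0$.

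\begin{theorem}[Lipschitz continuity up to an integrable error]\label{thm:lip}
The solution in Theorem \ref{thm:main} satisfies, for $0<\tau\leq1/C$ and all bounded intervals $I\subset\Omega$,
\begin{equation}\label{eq:lip}
\int_0^\infty\!\!\int_I\Big(|z(t+\tau,x)-z(t,x)|-C\tau\Big)_+^3\dd x\dd t\leq C\e^{4/3}\tau(1+|I|).
\end{equation}
\end{theorem}

\begin{corollary}[Shock-free limits]\label{cor:limit}
As $t\to\infty$, the entropy increases to a profile $s_\infty$ of locally bounded variation. Every sequence $t_m\to\infty$ has a subsequence along which $(p,u,s)(t_m+\cdot)$ converges in $C_\loc(\R,L^1_\loc(\Omega))$. The limit solves the Euler equations for all $t\in\R$, its entropy is $s_\infty$, and its pressure and velocity are Lipschitz continuous on $\R\times\Omega$.
\end{corollary}

The corollary is proved in Appendix \ref{app}. It confirms the loss of shocks observed in \cite{Vaynblat,SR}. It does not say whether the limits are quasiperiodic, as those computations also suggest.

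\section{Approximate solutions}\label{sec:scheme}
Until Subsection \ref{sec:proofs} the domain $\Omega$ is bounded. We use a large parameter $M$ and put
\begin{equation}\label{eq:parameters}
\eta=M^{-2},\qquad \beta=\e^{2/3},\qquad \alpha=M^2\beta .
\end{equation}
Take an $(\eta^2,d)$-partition with $Kd\leq\eta^2$, and rescale $t$ and $x$ so that $d=1$. This multiplies $\e$ by a fixed factor. The intervals of the partition are called \emph{pipes}. Their lengths lie in $[1,2]$, and their ends are \emph{junctions} or walls. We also fix a time $T$ and a mesh size $\delta=1/n$.

From now on $C$, $O(\cdot)$ and $\asymp$ depend only on $h$, $\bar p$ and $\Sigma$. We choose $M$ large in terms of these constants, then $\e$ small in terms of $M$, and finally $\delta$ small in terms of everything else, including $T$ and $\Omega$. Inequalities such as $M^2\alpha^2\leq\beta$ and $M\delta\leq\e^2$ are used without comment.

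\subsection{Wave curves}
Let $c=(-h_{pp})^{-1/2}$ be the sound speed. We describe states by
\[
Y=(w^+,w^-,s),\qquad w^\pm=\frac12\bigg(u\pm\int_{\bar p}^p\frac{\mathrm{d}q}{c(q,s)}\bigg),
\]
and write $[f]$ for the right value of $f$ minus the left value. The sound waves of family $\pm$ have characteristic speed $\pm c$, and $\partial_{w^\pm}(\pm c)>0$ by \eqref{eq:gas}. The \emph{strength} of such a wave is $\sigma=[w^\pm]$ and its \emph{size} is $|\sigma|$.

We use the following standard facts about weak waves \cite{Lax57,Smoller}. The state joined to $Y$ on the right by a wave of strength $\sigma$ is
\begin{equation}\label{eq:curve}
\Phi_\pm(\sigma)Y=Y+\sigma\mathbf e_\pm+\min(\sigma,0)^3\,\Xi_\pm(\sigma,Y),
\end{equation}
where $\mathbf e_\pm$ is the unit vector in the $w^\pm$ direction and $\Xi_\pm$ is smooth. The wave is a rarefaction if $\sigma\geq0$ and a shock if $\sigma<0$. The speed $\Lambda$ of a shock is smaller than the characteristic speed on its left and larger than that on its right, and
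\begin{equation}\label{eq:production}
-\Lambda[s]\asymp|\sigma|^3 .
\end{equation}
Across any wave, $[u]=\sigma+O(\sigma^2)$ and $[p]=\pm c\sigma+O(\sigma^2)$. From \eqref{eq:curve} we get
\begin{equation}\label{eq:commute}
\begin{aligned}
\Phi_+(\sigma)\Phi_-(\sigma')Y-\Phi_-(\sigma')\Phi_+(\sigma)Y&=O\big(|\sigma\sigma'|(\sigma^2+\sigma'^2)\big),\\
\Phi_\pm(\sigma')\Phi_\pm(\sigma)Y-\Phi_\pm(\sigma+\sigma')Y&=O\big(|\sigma\sigma'|(|\sigma|+|\sigma'|)\big),\\
\Phi_\pm(\sigma)Y'-\Phi_\pm(\sigma)Y-(Y'-Y)&=O\big(|\sigma|^3|Y'-Y|\big).
\end{aligned}
\end{equation}

\subsection{The scheme}
Divide each pipe into $n$ equal cells by \emph{nodes} $x_0<\dots<x_n$; the pipe is suppressed in the notation. In each cell, replace the data by their right limits at the midpoint. For $t<0$ the approximate solution equals this step function.

For $t\geq0$ each pipe carries an ordered list of interior nodes and \emph{fronts}, with a state between neighbours and at both ends. Neighbours may have the same position. A front has a family and a strength, and its two states always satisfy $Y_r=\Phi_\pm(\sigma)Y_l$. It moves with the shock speed if $\sigma<0$, and with speed $\pm c(Y_l)$ if $\sigma\geq0$. Nodes are at rest and may carry any jump.

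Two neighbours interact when they have the same position and the left one is faster. Simultaneous interactions are carried out one at a time, and each is assigned a \emph{defect}.
\begin{enumerate}[label=(I\arabic*)]
\item A front and an interior node change places. The strength is kept and the state between them is recomputed. The defect is $|\sigma|^3|[Y]|$, with $[Y]$ the jump at the node.
\item A $+$ front and a $-$ front change places and keep their strengths. The defect is $|\sigma\sigma'|(\sigma^2+\sigma'^2)$.
\item Two fronts of one family merge into a front of strength $\sigma+\sigma'$. The defect is $|\sigma\sigma'|(|\sigma|+|\sigma'|)$.
\end{enumerate}
In (I2) and (I3) the state on the left is kept, and the states on the right are recomputed from $Y_r=\Phi_\pm(\sigma)Y_l$ as far as the next node. The defect is charged to that node; in (I1) it is charged to the node involved. A front that reaches the end of its pipe is \emph{absorbed}: it is deleted together with the state ahead of it.

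The \emph{mismatch} at an interior node or a junction is $|[p]|+|[u]|$, and at a wall it is $|u|$. At each time $t_k=k\delta$, $k\geq0$, we perform a \emph{restart}. It removes every mismatch by emitting a $-$ wave to the left and a $+$ wave to the right, or a single wave at a wall. The linearized equations for the strengths are
\begin{equation}\label{eq:riemann}
[u]=\sigma_++\sigma_-,\qquad [p]=c_r\sigma_+-c_l\sigma_- .
\end{equation}
So the strengths exist and are bounded by $C$ times the mismatch, however large the jump of $s$ is. An emitted rarefaction is split into fronts of strength at most $\delta^3$. At an interior node, the cubed sizes of the emitted shocks are counted as defects.

Between restarts there are finitely many interactions, since no fronts are created and each pair changes places at most once. Two rarefaction fronts of one family never interact, so positive strengths remain at most $\delta^3$. Emitted fronts are called \emph{seeds}. The strength of a front is the sum of the strengths of the seeds that have merged into it, and its \emph{weight} is the sum of their sizes. Every seed is absorbed within a time $O(1)$.

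\emph{Step $k$} consists of all events after restart $k-1$, up to and including restart $k$. Let $\nu_{jk}$ be the total size of the fronts that cross $x_j$ in step $k$. For $j\in\{0,n\}$ we count instead the fronts of the pipe that are absorbed or emitted there. Let $P_{jk}$ be the sum of the defects charged to $x_j$ in step $k$. To $P_{j0}$ we add the size of the jump of the discretized $f_2$ if $x_j$ is interior, and the initial mismatch otherwise. These additions amount to $O(\e)$ in each pipe.

The letter $J$ denotes a set of consecutive steps, of duration $|J|\in[\delta,1]$. For a sequence $\mu=(\mu_k)$ we write $\mu(J)=\sum_{k\in J}\mu_k$.

\subsection{The induction hypothesis}
Let $\bar s$ be the mean of $s_0$ over the pipe. We assume that the scheme has been run through step $k_*$, where $t_*=t_{k_*}\leq T$, and that up to this point, in every pipe,
\begin{equation}\label{H}
|w^\pm|\leq\alpha,\qquad |s-\bar s|\leq\eta,\qquad \nu_j(J)\leq M|J|+\alpha,\qquad P\coloneqq\sum_{j,k}P_{jk}\leq\beta. \tag{H}
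\end{equation}
This hypothesis is in force until Subsection \ref{sec:proofs}, and only times up to $t_*$ are considered. We write $Z_j$ for the largest value of $|[Y]|$ at the interior node $x_j$.

At a junction, let $a_k$ and $b_k$ be the sums of the strengths absorbed from the left and from the right in step $k$. Let $a_k'$ and $b_k'$ be the strengths emitted to the right and to the left. With $c_L,c_R$ the values of $c(\bar p,\bar s)$ in the two pipes, set $\kappa=(c_L-c_R)/(c_L+c_R)$. Note that $|\kappa|\leq1-1/C$.

\begin{lemma}\label{lem:step}
The following hold in every pipe.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The jump of $s$ at an interior node $x_j$ never differs from its initial value by more than $C\sum_kP_{jk}$, and $\sum_jZ_j\leq\eta$.
\item During step $k\geq1$, the mismatch at an interior node and the total size emitted there are at most $C(Z_j\nu_{jk}+P_{jk})$. For $k=0$ the bound is $C(\eta^2\delta+P_{j0})$.
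\item At a junction,
\begin{equation}\label{eq:scatter}
a_k'=(1+\kappa)a_k+\kappa b_k+O(D_k),\qquad b_k'=-\kappa a_k+(1-\kappa)b_k+O(D_k),
\end{equation}
where $D_k$ is the sum of $\eta\nu_{jk}+P_{jk}$ over the two pipe ends that meet there. At a wall, the emitted strength equals the sum of the absorbed strengths up to $O(D_k)$. In both cases the mismatch is $O(\nu_{jk}+P_{jk})$, summed over the same ends.
\item The seeds born in a time interval of length one have total size at most $CM$.
\end{enumerate}
\end{lemma}

\begin{proof}
The fronts in a cell have entered it, or been born at its ends, during the last $O(1)$ steps. By \eqref{H} their total size is $O(\alpha)$. Hence, by \eqref{eq:commute}, a recomputation changes states by at most $C$ times the defect, and every interaction changes $[Y]$ at a node by at most $C$ times the defect charged to it. A restart changes $[s]$ only through the emitted shocks. This gives the first claim in (i). Just after a restart we have $|[Y]|\leq C|[s]|$, so $\sum_jZ_j\leq C(\eta^2+P)\leq\eta$.

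In (I1) both states at the node move by $O(|\sigma|)$, while their difference changes only by a multiple of the defect. So $[p]$ and $[u]$ change by $O(|\sigma|Z_j)$. This proves (ii) for $k\geq1$. For $k=0$ use $\operatorname{Lip}(f_1)\leq\eta^2$.

At a junction, absorption and recomputation give $[u]=a_k+b_k+O(D_k)$ and $[p]=c_La_k-c_Rb_k+O(D_k)$ just before the restart. Solving \eqref{eq:riemann} yields \eqref{eq:scatter}. A wall is treated in the same way, using only $u$. Finally, (iv) follows from (i), (ii) and \eqref{H}.
\end{proof}

\begin{lemma}\label{lem:energy}
There is a constant $C_*$, independent of $\delta$ and $t_*$, with the following property. On $(0,t_*)\times\Omega$, the equations \eqref{eq:euler} and the inequality $s_t\geq0$ hold up to measures of mass at most $C_*\delta$, and $\int|u|\dd t\leq C_*\delta$ at each wall. Moreover,
\begin{equation}\label{eq:energy}
\sup_{t\leq t_*}\int_\Omega\big(|z(t)|^2+|s(t)-s(0)|\big)\dd x+\int_0^{t_*}\sum_{\textup{shocks}}|\sigma|^3\dd t\leq C\e^2 .
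\end{equation}
\end{lemma}

\begin{proof}
Shocks satisfy the Rankine--Hugoniot conditions and raise $s$. A rarefaction front leaves $s$ unchanged and violates those conditions by $O(\delta^3|\sigma|)$. At a node, the flux $(-u,p,pu)$ jumps by at most $C$ times the mismatch, and each mismatch lasts for one step of length $\delta$. A recomputation changes $Y$ by a multiple of the defect on a set of length at most $2\delta$. Summing these errors with Lemma \ref{lem:step} and \eqref{H} proves the first assertion.

Since $h_{pp}<0$, we have
\[
e+\tfrac12u^2+\bar pv=h(\bar p,s)+Q,\qquad Q\asymp|z|^2 .
\]
The integral of the left side is constant up to $C_*\delta$. By \eqref{eq:production} and $h_s>0$, the integral of $h(\bar p,s)$ increases at a rate comparable to $\sum_{\text{shocks}}|\sigma|^3$, again up to a total error $C_*\delta$. The same sum bounds the growth of $\int|s(t)-s(0)|\dd x$. As $\int Q\dd x\leq C\e^2$ initially, \eqref{eq:energy} follows.
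\end{proof}

Follow each seed until it is absorbed, or until time $t_*$. The seeds that end in the same front form a \emph{tree}, whose weight $W$ is their total size.

\begin{lemma}\label{lem:trees}
If the seeds born in a pipe in any unit time interval have total size at most $m$, then $P\leq C\e+C(1+m)\sum W^3$, the sum being over the trees of the pipe.
\end{lemma}

\begin{proof}
Fix a tree. Its fronts have size at most $W$, and each size is at most the total size of the seeds in that front. Each pair of its seeds merges once, so its defects of type (I3) add up to at most $W^3$. Each seed crosses each node at most once, so those of type (I1) add up to at most $W^3\sum_j Z_j$. Each seed meets each seed of the other family at most once, and only seeds of total size $O(m)$. So the terms $|\sigma|^3|\sigma'|$ in (I2), with $\sigma$ in the tree, add up to $O(mW^3)$. The cubed sizes of its seeds add up to at most $W^3$.
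\end{proof}

\section{One-sided estimates and the height bound}\label{sec:height}
We work with the $+$ family in one pipe. It enters at $x_0$ and leaves at $x_n$, and we treat $x$ as the evolution variable. All statements hold for the $-$ family with the direction of $x$ reversed.

\subsection{Preliminary results}
A \emph{section} is a vertical line $x=\xi$ that either is a node, or lies inside a cell and contains no interaction point. A \emph{passage} is a crossing of the section by a $+$ front. At $x_0$ this means an emission, and at $x_n$ an absorption. States at $x_0$ are taken from the right, and at other nodes from the left. The passages through a section are linearly ordered. Fronts can merge but cannot overtake, so this order is weakly preserved from one section to the next.

A \emph{cut} is a time on a section, together with a compatible place in the order of passages. From a cut we draw a curve backward in time, keeping its place among the $+$ fronts. The curve moves with the speed $c$ of the state in which it lies, and crosses nodes and $-$ fronts. Going backward, such a curve moves away from shocks of the $+$ family. If it is about to cross a rarefaction front of that family, it follows the front instead. Since there are finitely many events, we obtain a piecewise linear curve $t=\gamma(x)$, defined down to $x_0$, with
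\begin{equation}\label{eq:char}
\gamma'=1/c+O(\delta^3).
\end{equation}
Curves from different cuts on a section may coalesce, but they do not cross.

Two cuts on a section $\xi>x_0$ bound a \emph{tube} $\gamma_1(x)\leq t\leq\gamma_2(x)$, $x_0\leq x\leq\xi$, which \emph{ends} at $\xi$. Its fronts are those that merge into the passages between the two cuts. We only consider tubes of duration $O(1)$ at $\xi$. To a tube we attach the following numbers:
\begin{itemize}
\item $N$, the sum of the strengths of its passages at $\xi$, and $N^+$, the sum of the positive ones;
\item $W_0$, the total size of its seeds born at $x_0$; $B$, the total size of its other seeds; and $W=W_0+B$;
\item its width, its largest width and its error,
\begin{equation}\label{eq:width}
\ell(x)=\int_{\gamma_1(x)}^{\gamma_2(x)}c^{1/2}\dd t,\qquad L=\sup_x\ell(x),\qquad E=\eta(W_0+L)+B+\delta .
\end{equation}
\end{itemize}
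On any section, the strengths of the passages of the tube add up to $N$, with an error of at most $B$.

\begin{lemma}\label{lem:tube}
There is a constant $\lambda\asymp1$, depending only on the pipe, such that every tube satisfies
\begin{equation}\label{eq:affine}
|\ell(x')-\ell(x)-\lambda(x'-x)N|\leq CE,\qquad x_0\leq x\leq x'\leq\xi .
\end{equation}
In particular, for every $x\in[x_0,\xi]$,
\begin{equation}\label{eq:L}
L\leq C\big(\ell(x)+|N|+E\big).
\end{equation}
If $\xi\geq x_0+\frac14$, then also
\begin{equation}\label{eq:onesided}
N^+\leq C\big(\ell(\xi)+E\big).
\end{equation}
\end{lemma}

\begin{proof}
Inside a cell, $Y$ jumps only across fronts and across the horizontal segments on which states were recomputed. Consider such a discontinuity inside the tube. Let $\Lambda$ be its speed, with $1/\Lambda=0$ for a horizontal segment. Let $c_1$ and $c_2$ be the sound speeds just before and just after it on a vertical line. By \eqref{eq:char}, the ends of the integral in \eqref{eq:width} contribute to $\ell'$ the increment of $c^{-1/2}$ from $\gamma_1$ to $\gamma_2$, up to $O(\delta^3)$. Writing this increment as a sum of jumps, we find for almost every $x$ that
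\begin{equation}\label{eq:derivative}
\ell'(x)=\sum\big(c_1^{1/2}-c_2^{1/2}\big)\bigg(\frac1{\sqrt{c_1c_2}}+\frac1\Lambda\bigg)+O(\delta^3).
\end{equation}

For a $+$ front the earlier state is the right one. Its term is therefore $\lambda\sigma+O(\eta|\sigma|)$, where $\lambda$ is the value of $2c^{-1}\partial_{w^+}c^{1/2}$ at $(0,0,\bar s)$. After integration, these terms give $\lambda(x'-x)N+O(B+\eta W)$.

For a $-$ front the second bracket in \eqref{eq:derivative} is $O(|\sigma|)$, so its term is $O(\sigma^2)=O(\alpha|\sigma|)$. The path of a $-$ seed stays in the tube over an $x$-interval of length $O(L)$. The $-$ seeds that meet the tube have total size $O(M)$, by Lemma \ref{lem:step}(iv). So these terms contribute $O(\alpha ML)=O(\eta L)$.

The horizontal segments contribute $O(\delta P)$. At an interior node, $\ell$ jumps by $O(Z_j\ell(x_j))$, and these jumps add up to $O(\eta L)$. This proves \eqref{eq:affine} and \eqref{eq:L}.

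For \eqref{eq:onesided}, group the passages at $\xi$ into maximal runs with nonnegative strengths. Each run defines a smaller tube, and these tubes do not overlap. Every shock contains a seed that is a shock, and $O(\delta^{-2})$ such seeds are born in a bounded time. So there are $O(\delta^{-2})$ runs. Apply the computation above to each run on $[x_0,\xi]$ and add. The terms $O(\delta^3)$ add up to $O(\delta)$. All the other errors are additive over non-overlapping tubes, so they add up to $O(E)$. The widths at $x_0$ are nonnegative, and those at $\xi$ add up to at most $\ell(\xi)$. Hence $\lambda(\xi-x_0)N^+\leq\ell(\xi)+CE$.
\end{proof}

A tube meets each node during a time $O(L)$, and it contains $O(1+L/\delta)$ nodes at $t=0$. Lemma \ref{lem:step} and \eqref{H} thus give $E\leq C\eta(ML+\alpha)+C\beta$. By \eqref{eq:parameters} and \eqref{eq:L}, and since $M$ is large,
\begin{equation}\label{eq:E}
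E\leq C\Big(\frac LM+\beta\Big),\qquad L\leq C\big(\ell(\xi)+|N|+\beta\big).
\end{equation}

\subsection{Deriving the height bound}
The next proposition improves the first three bounds in \eqref{H}. Its proof only looks backward in time.

\begin{proposition}\label{prop:height}
The following hold in every pipe.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every tube satisfies $W\leq C(\ell(\xi)+\beta)$, and $\nu_j(J)\leq C(|J|+\beta)$ for all $j$ and $J$.
\item At any time, the weights of the fronts and the mismatches of the nodes in an interval $I$ add up to at most $C(|I|+\beta)$.
\item $|w^\pm|\leq C\beta$ and $|s-\bar s|\leq\eta/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the height on a good section.} Let $\xi\in(x_0+\frac14,x_0+\frac12)$ be a section inside a cell. Take two states on it, at times $t\leq t'$ with $t'-t=O(1)$, and the tube between them. A passage of strength $\sigma$ changes $w^+$ by $-\sigma$. Otherwise $w^+$ changes on the section only through $-$ fronts, by $O(|\sigma|^3)$ each, and through recomputations. These changes add up to $O(\alpha^2M+P)$, so
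\begin{equation}\label{eq:net}
w^+(t,\xi)-w^+(t',\xi)=N+O(\beta).
\end{equation}
If $N\geq0$, then \eqref{eq:onesided} and \eqref{eq:E} give $N\leq C(t'-t+N/M+\beta)$. In all cases, therefore,
\begin{equation}\label{eq:oleinik}
w^+(t,\xi)-w^+(t',\xi)\leq C(t'-t+\beta).
\end{equation}

Let $t^\circ\leq t_*$, and let $R=O(1)$ be large. By \eqref{eq:energy} we can choose $\xi$ so that
\[
\int_{t^\circ-R}^{t^\circ}|w^+(t,\xi)|^2\dd t\leq C\e^2=C\beta^3 .
\]
The mean of $|w^+(\cdot,\xi)|$ over any subinterval of length $\beta$ is then $O(\beta)$. Use \eqref{eq:oleinik} to compare a state with the mean over the following interval, and with the mean over the preceding one. We obtain $|w^+|\leq C\beta$ for all states on the section with $t^\circ-R+\beta\leq t\leq t^\circ-\beta$.

\emph{Step 2: the exit.} Consider the tube that ends at $x_n$ and contains the passages during $J$. Let $t^\circ$ be the last time in $J$. The tube crosses the section from Step 1 within the stated range of times. By \eqref{eq:net}, $|N|\leq C\beta+B$. With \eqref{eq:E} and \eqref{eq:onesided}, this gives
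\begin{equation}\label{eq:exit}
|N|\leq C\Big(\frac{|J|}M+\beta\Big),\qquad 2N^+-N\leq C(|J|+\beta).
\end{equation}
The quantity $2N^+-N$ is the total size of the passages.

\emph{Step 3: the entrance.} The bounds \eqref{eq:exit} hold at the exit of every pipe, for both families. Also $D(J)\leq C(|J|/M+\beta)$ by \eqref{H}. So, by Lemma \ref{lem:step}(iii), the strengths emitted at $x_0$ during $J$ have sum $O(|J|/M+\beta)$ and total size $O(|J|+\beta)$.

Now take any tube. Its seeds born at $x_0$ are those of some consecutive restarts, together with parts of at most two more restarts. Each of these parts has size $O(\beta)$. Hence
\[
W_0\leq C(L+\beta),\qquad |N|\leq C\Big(\frac LM+\beta\Big)+B.
\]
By \eqref{eq:E} we get $L\leq C(\ell(\xi)+\beta)$, and then $W\leq C(\ell(\xi)+\beta)$. This proves (i).

\emph{Step 4: horizontal intervals.} Let $x_j$ be the last node to the left of the $+$ fronts in $I$. Each of their seeds has passed $x_j$, or has been born at $x_j$ or in $I$, within the last $O(|I|+\delta)$ units of time. By (i) and Lemma \ref{lem:step}, these seeds have total size $O(|I|+\beta)$. The $-$ fronts are treated in the same way, and Lemma \ref{lem:step} also bounds the mismatches. This proves (ii).

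It follows that $z$ varies by $O(\beta)$ on any interval of length $\beta$. By \eqref{eq:energy}, such an interval contains a point where $|z|\leq C\e\beta^{-1/2}=C\beta$. So $|w^\pm|\leq C\beta$. Finally, by Lemma \ref{lem:step}(i) the variation of $s$ in the pipe is $O(\eta^2+\beta)$, and by \eqref{eq:energy} its mean is $\bar s+O(\eta^2+\e^2)$. This proves (iii).
\end{proof}

By (i) and Lemma \ref{lem:step}, we may now take $m=C$ in Lemma \ref{lem:trees}. By (i) and (ii), every tree has weight $O(\beta)$. So the defects add up to $O(\beta^2)$ per unit time. It remains to bound them over \emph{all} time.

\section{The variation of the entropy}\label{sec:entropy}

\subsection{A measure of concentration}
For a nonnegative sequence $\mu=(\mu_k)_{k\leq k_*}$ and a level $A\geq0$, define
\begin{equation}\label{eq:norm}
\|\mu\|_A=\sup\bigg(\sum_i\big(\mu(J_i)-A|J_i|\big)_+^3\bigg)^{1/3},
\end{equation}
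where the supremum is over all families of disjoint sets $J_i$ of consecutive steps with $|J_i|\leq1$. This quantity increases with $\mu$ and decreases with $A$. It satisfies
\[
\|\mu+\mu'\|_{A+A'}\leq\|\mu\|_A+\|\mu'\|_{A'},\qquad \|\theta\mu\|_{\theta A}=\theta\|\mu\|_A\quad(\theta>0).
\]
Taking the maximum over all nodes of all pipes, we set
\[
\Psi=\max\|\nu_j\|_M<\infty,\qquad \rho=\frac{\Psi}{M}+\beta^{2/3}.
\]
We call $\mu$ \emph{controlled} if $\|\mu\|_C\leq C\rho$. As always, $C$ is independent of $M$. A sequence bounded by a fixed multiple of a finite sum of controlled sequences is controlled. Our goal is to show that every $\nu_j$ is controlled.

There are three immediate examples. The first is $\nu_j/M$, and the second is $(P_{jk})_k$, whose sum is at most $\beta$. In particular $(D_k)$ is controlled. The third is the restriction of $\nu_j$ to a time interval of length $O(1)$. Indeed, by Proposition \ref{prop:height}(i), for $A=C$ the excesses in \eqref{eq:norm} are then $O(\beta)$ each and $O(1)$ in total.

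A \emph{family} is a collection of tubes that end at the same section and do not overlap, in the sense that no cut of one tube lies strictly between the cuts of another. For quantities $X_i$ and $X_i'$ attached to its members, we write $X\preceq X'$ if
\[
X_i\leq C(X_i'+\delta)+r_i,\qquad\text{where } r_i\geq0\text{ and }\sum_ir_i^3\leq C\rho^3 .
\]

\begin{lemma}\label{lem:share}
Every family satisfies, for any section $x$ that it crosses,
\begin{equation}\label{eq:family}
L\preceq\ell(x)+|N|,\qquad E\preceq\frac{\ell(x)+|N|}M .
\end{equation}
Moreover, suppose that the total size of the passages at a node $x_j$, step by step, is a controlled sequence. Then the total size of the passages of each tube at $x_j$ is $\preceq\ell(x_j)$. The same holds if only positive passages are counted.
\end{lemma}

\begin{proof}
Fix a node $x_j$ and a sequence $\mu$. Suppose that the $i$th tube receives a share $\theta_{ik}\mu_k$ of $\mu_k$, where $\theta_{ik}\geq0$ and $\sum_i\theta_{ik}\leq1$. Suppose also that $\theta_{ik}=0$ unless $[t_{k-1},t_k]$ meets the time interval that the tube occupies at $x_j$. We claim that
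\begin{equation}\label{eq:share}
\sum_k\theta_{ik}\mu_k\leq CA\big(\ell_i(x_j)+\delta\big)+r_i,\qquad \sum_ir_i^3\leq C\|\mu\|_A^3 .
\end{equation}
The steps contained in the time interval of the $i$th tube form $O(1)$ sets $J$, and different tubes give disjoint sets. Their contribution obeys \eqref{eq:share} by definition. At most four other steps meet that interval. Each contributes at most $A\delta+\theta_{ik}(\mu_k-A\delta)_+$, and
\[
\sum_{i,k}\theta_{ik}^3(\mu_k-A\delta)_+^3\leq\|\mu\|_A^3 .
\]
This proves \eqref{eq:share}, and with it the last two statements of the lemma.

Now share the seeds born at $x_j$ among the tubes that contain them. Apply \eqref{eq:share} with $\mu=\nu_j$ and $A=M$. Multiply by $\eta$ if $j=0$ and by $CZ_j$ if $x_j$ is interior, and add over $j$. By Lemma \ref{lem:step} and Minkowski's inequality,
\[
\eta W_0+B\leq C\eta M(L+\delta)+r,\qquad \|r\|_{\ell^3}\leq C(\eta\Psi+P)\leq C\rho .
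\]
This includes the terms $\eta^2\delta$ from step $0$, which add up to $O(\eta^2(L+\delta))$. Thus $E\preceq L/M$, and \eqref{eq:family} follows from \eqref{eq:L}.
\end{proof}

The next lemma is a converse. A tube is called \emph{simple} if its cuts lie immediately before and after a single passage, so that $\ell(\xi)=0$.

\begin{lemma}\label{lem:converse}
Let $x_j$ be a node and $\xi>x_j$ a section. For a tube that ends at $\xi$, let $m$ be the total size of its passages at $x_j$. Suppose that $m\preceq\ell(x_j)$ for every family, and that $m\preceq0$ for the family of all simple tubes. Then the total size of the passages at $x_j$ is controlled.
\end{lemma}

\begin{proof}
By the third example above, we may discard the last $O(1)$ units of time. All remaining passages at $x_j$ then reach $\xi$ before time $t_*$.

Let $J_i$ be disjoint. Follow the passages at $x_j$ during $J_i$ forward to $\xi$. Let $\pi_i$ and $\pi_i'$ be the first and the last passage obtained there. If $\pi_i\neq\pi_i'$, place one cut just after $\pi_i$ and one just before $\pi_i'$. The resulting tubes form a family, since order is preserved. The $i$th tube lies between two fronts that pass $x_j$ during $J_i$, so $\ell_i(x_j)\leq C|J_i|$. The passages at $x_j$ that belong to it therefore have total size $\preceq|J_i|$.

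The other passages during $J_i$ end in $\pi_i$ or $\pi_i'$. Let $m_{i,\pi}$ be the total size of those that end in $\pi$. By assumption $\sum_im_{i,\pi}\leq C\delta+r_\pi$, with $\sum_\pi r_\pi^3\leq C\rho^3$. The function $y\mapsto(y-C\delta)_+^3$ is superadditive on $[0,\infty)$, so
\[
\sum_{i,\pi}(m_{i,\pi}-C\delta)_+^3\leq C\rho^3 .
\]
Since $\delta\leq|J_i|$, the lemma follows.
\end{proof}

\subsection{Bounding the concentration by the dissipation}
\begin{proposition}\label{prop:entropy}
We have $\Psi\leq C\beta^{2/3}$, and $P\leq C\e$ in every pipe.
\end{proposition}

\begin{proof}
\emph{Step 1: the positive strengths at the exit are controlled.} Let $J_i$ be disjoint, and take the tubes that end at $x_n$ and contain the passages during $J_i$. By \eqref{eq:onesided} and \eqref{eq:family},
\[
N^+\preceq|J|+\frac{|N|}M\leq|J|+\frac{\nu_n(J)}M\preceq|J| .
\]

\emph{Step 2: if the positive strengths emitted at $x_0$ are controlled, then so is the total size emitted there.} By \eqref{eq:energy}, there is a section $\xi\geq x_0+\frac12$ whose passages satisfy
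\begin{equation}\label{eq:good}
\sum|\sigma|^3\leq C\e^2\leq C\rho^3 .
\end{equation}
Here the rarefaction fronts contribute only $O(\delta^6(1+T))$.

Take a family that ends at $\xi$. Let $W_0^+$ be the sum of the positive strengths among the seeds of a tube born at $x_0$. By Lemma \ref{lem:share}, $W_0^+\preceq\ell(x_0)$. We have $N\leq W_0^++B$. Since $\ell(\xi)\geq0$, \eqref{eq:affine} also gives $-N\leq C(\ell(x_0)+E)$. Hence $|N|\preceq\ell(x_0)+E$, and \eqref{eq:family} improves this to $|N|+E\preceq\ell(x_0)$. Consequently,
\[
W_0\leq2W_0^++|N|+B\preceq\ell(x_0).
\]
For the simple tubes, \eqref{eq:family} and \eqref{eq:good} give $\ell(x_0)\leq L\preceq|N|\preceq0$, so $W_0\preceq0$. Lemma \ref{lem:converse} now applies.

\emph{Step 3: the junctions.} By symmetry we may assume $\kappa\geq0$. Write $a=a^+-a^-$ and $b=b^+-b^-$, where $a^+,b^+$ are the total sizes of the absorbed rarefaction fronts and $a^-,b^-$ those of the absorbed shocks. By Step 1, $a^+$ and $b^+$ are controlled.

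Both coefficients in the first equation of \eqref{eq:scatter} are nonnegative. Therefore
\[
\max(a',0)\leq2a^++b^++CD,\qquad a^-\leq|a'|+2a^++b^++CD .
\]
The first inequality, and Step 2 in the right-hand pipe, show that $|a'|$ is controlled. The second then shows that $a^-$ is controlled. The other equation of \eqref{eq:scatter} gives
\[
\max(b',0)\leq a^-+b^++CD,\qquad (1-\kappa)b^-\leq|b'|+a^-+b^++CD .
\]
By Step 2 in the left-hand pipe, $|b'|$ is controlled, and hence so is $b^-$. At a wall, the first half of this argument suffices. Th, $\nu_0$ and $\nu_n$ are controlled in every pipe.

\emph{Step 4: the interior.} Take a family that ends at $x_n$. By Step 3 and Lemma \ref{lem:share},
\[
|N|\preceq\ell(x_n),\qquad |N|\leq W=W_0+B\preceq\ell(x_0)+E .
\]
Let $x$ be any section. By \eqref{eq:affine}, $\min(\ell(x_0),\ell(x_n))\leq\ell(x)+CE$. Hence $|N|\preceq\ell(x)+E$. Then \eqref{eq:family} gives $L+E\preceq\ell(x)$, and so
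\begin{equation}\label{eq:W}
W\preceq\ell(x).
\end{equation}
Taking $x=x_n$, we get $W\preceq0$ for the simple tubes. By Lemma \ref{lem:converse}, applied to both families of waves, every $\nu_j$ is controlled.

We have shown that $\|\nu_j\|_C\leq C(\Psi/M+\beta^{2/3})$, with $C$ independent of $M$. If $M\geq2C$, it follows that $\Psi\leq C\beta^{2/3}$ and $\rho^3\leq C\beta^2$.

The trees that have been absorbed are exactly the simple tubes that end at the exit. Their weights satisfy $W\leq C\delta+r$ and add up to $O(1+T)$. Hence the sum of their cubes is at most $C\rho^3+C\delta^2(1+T)\leq C\beta^2$. The trees still present at time $t_*$ also contribute $O(\beta^2)$, by Proposition \ref{prop:height}(ii). Lemma \ref{lem:trees} gives $P\leq C\e+C\beta^2\leq C\e$.
\end{proof}

\subsection{Proofs of the theorems}\label{sec:proofs}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Omega$ be bounded. By \eqref{eq:data}, the hypothesis \eqref{H} holds for $k_*=0$. Assume it for some $k_*$, and consider the next step.

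Fronts travel a distance $O(\delta)$ in one step. By Proposition \ref{prop:height}(ii), every front in this step has weight $O(\beta)$, and the fronts passing any point have total size $O(\beta)$. The estimates in the proofs of Lemmas \ref{lem:step} and \ref{lem:trees} can be applied event by event. They show that no state moves by more than $O(\beta)$, that the restart emits a total size $O(\beta)$ at each node, and that the defects of the step add up to $O(\beta^2)$ in each pipe. Together with Propositions \ref{prop:height} and \ref{prop:entropy}, this gives, through step $k_*+1$,
\[
|w^\pm|\leq C\beta,\qquad |s-\bar s|\leq\frac\eta2+C\beta,\qquad \nu_j(J)\leq C(|J|+\beta),\qquad P\leq C\e .
\]
For large $M$ and small $\e$ these imply \eqref{H}. So the scheme runs up to time $T$, and all the estimates hold there.

In each pipe, the approximate solutions are bounded and have uniformly bounded variation. They also satisfy $\|Y(t)-Y(t')\|_{L^1}\leq C(|t-t'|+\delta)$. Let $T\to\infty$, and let $\delta\to0$ so fast that all the requirements on $\delta$ hold and $C_*\delta\to0$. By Helly's theorem and a diagonal argument, a subsequence converges in $L^1(\Omega)$ for every $t\geq0$. The limit is Lipschitz continuous in time with values in $L^1$. By Lemma \ref{lem:energy}, it is an entropy solution.

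The bounds \eqref{eq:mainz} follow from \eqref{eq:energy} and Proposition \ref{prop:height}. For \eqref{eq:mains}, consider $s(t)-s(0)$ for an approximate solution in one pipe. Its jumps at interior nodes add up to $O(P)$, by Lemma \ref{lem:step}(i). Its jumps at shocks add up to $O(\beta^2)$, and its mean is $O(\e^2)$. So its variation and its supremum in the pipe are $O(\e)$, and the latter bounds its jumps at the junctions. These estimates pass to the limit.

If $\Omega=\R$, place walls at two points of the partition and solve the problem between them. Neither the admissible size of $\e$ nor the constants depend on the number of pipes. We may therefore send the walls to $\pm\infty$ and use Helly's theorem once more. Undoing the rescaling completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lip}]
We work in the rescaled variables, with $2\delta<\tau\leq\frac12$. Let $z_j(t)$ be the left trace of an approximate solution at an interior node $x_j$. By Lemma \ref{lem:step}, during a set $J$ of steps $k\geq1$ it varies by at most $C\sum_{k\in J}(\nu_{jk}+P_{jk})$.

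For $0<t<3\tau$, the intervals $[t+3m\tau,t+3m\tau+\tau]$, $m\geq0$, are covered by disjoint sets $J$ of duration at most $2\tau$. Proposition \ref{prop:entropy} therefore gives
\[
\sum_m\Big(|z_j(t+3m\tau+\tau)-z_j(t+3m\tau)|-CM\tau\Big)_+^3\leq C\beta^2,
\]
where we sum over the intervals contained in $[0,T-1]$. Integrate over $t\in(0,3\tau)$, multiply by the length of a cell, and sum over the interior nodes of the pipe. Replacing $z$ by $z_j$ in the cell to the left of $x_j$, and omitting the last cell, causes an error $O(\delta)$ in $L^1$ at each time. Passing to the limit, first on bounded time intervals, we obtain \eqref{eq:lip}.
\end{proof}

\appendix
\section{Proof of Corollary \ref{cor:limit}}\label{app}
Since $s_t\geq0$, the bounds \eqref{eq:mains} show that $s(t)$ increases to a limit $s_\infty$ of locally bounded variation. The translates $(p,u,s)(t_m+\cdot)$ are bounded, have locally bounded variation in $x$, and are Lipschitz continuous in time with values in $L^1_\loc$, all uniformly in $m$. By the theorems of Helly and Arzel\`a--Ascoli, a subsequence converges in $C_\loc(\R,L^1_\loc(\Omega))$ to a weak solution $(p^*,u^*,s_\infty)$.

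The integral in \eqref{eq:lip} is finite, so its part over $t>t_m-R$ tends to zero for every fixed $R$. Hence, for every small $\tau>0$,
\[
|(p^*,u^*)(t+\tau,x)-(p^*,u^*)(t,x)|\leq C\tau\qquad\text{for a.e. }(t,x).
\]
So $p^*_t$ and $u^*_t$ are bounded, and so is the time derivative of $v^*=h_p(p^*,s_\infty)$. The equations $u^*_x=v^*_t$ and $p^*_x=-u^*_t$ then show that $p^*$ and $u^*$ are Lipschitz continuous in $x$ as well. \qed

\begin{thebibliography}{99}

\bibitem{BJ} P. Baiti and H. K. Jenssen, \emph{On the front-tracking algorithm}, J. Math. Anal. Appl. 217 (1998), 395--404.

\bibitem{Bressan} A. Bressan, \emph{Hyperbolic Systems of Conservation Laws: The One-Dimensional Cauchy Problem}, Oxford University Press, 2000.

\bibitem{BC} A. Bressan and R. M. Colombo, \emph{Decay of positive waves in nonlinear systems of conservation laws}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 26 (1998), 133--160.

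\bibitem{Glimm} J. Glimm, \emph{Solutions in the large for nonlinear hyperbolic systems of equations}, Comm. Pure Appl. Math. 18 (1965), 697--715.

\bibitem{GL} J. Glimm and P. D. Lax, \emph{Decay of solutions of systems of nonlinear hyperbolic conservation laws}, Mem. Amer. Math. Soc. 101 (1970).

\bibitem{Lax57} P. D. Lax, \emph{Hyperbolic systems of conservation laws II}, Comm. Pure Appl. Math. 10 (1957), 537--566.

\bibitem{Lax64} P. D. Lax, \emph{Development of singularities of solutions of nonlinear hyperbolic partial differential equations}, J. Math. Phys. 5 (1964), 611--613.

\bibitem{Lewicka} M. Lewicka, \emph{Well-posedness for hyperbolic systems of conservation laws with large BV data}, Arch. Ration. Mech. Anal. 173 (2004), 415--445.

\bibitem{Liu} T.-P. Liu, \emph{Solutions in the large for the equations of nonisentropic gas dynamics}, Indiana Univ. Math. J. 26 (1977), 147--177.

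\bibitem{MX} O. I. H. M{\ae}hlen and J. Xue, \emph{One-sided H\"older regularity of global weak solutions of negative order dispersive equations}, arXiv:2107.01039.

\bibitem{MR} A. Majda and R. Rosales, \emph{Resonantly interacting weakly nonlinear hyperbolic waves I. A single space variable}, Stud. Appl. Math. 71 (1984), 149--179.

\bibitem{MRS} A. Majda, R. Rosales and M. Schonbek, \emph{A canonical system of integrodifferential equations arising in resonant nonlinear acoustics}, Stud. Appl. Math. 79 (1988), 205--262.

\bibitem{Pego} R. L. Pego, \emph{Some explicit resonating waves in weakly nonlinear gas dynamics}, Stud. Appl. Math. 79 (1988), 263--270.

\bibitem{QX15} P. Qu and Z. Xin, \emph{Long time existence of entropy solutions to the one-dimensional non-isentropic Euler equations with periodic initial data}, Arch. Ration. Mech. Anal. 216 (2015), 221--259.

\bibitem{QX16} P. Qu and Z. Xin, \emph{Global entropy solutions to weakly nonlinear gas dynamics}, arXiv:1606.00555.

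\bibitem{Schochet} S. Schochet, \emph{Sufficient conditions for local existence via Glimm's scheme for large BV data}, J. Differential Equations 89 (1991), 317--354.

\bibitem{SR} M. Shefter and R. R. Rosales, \emph{Quasiperiodic solutions in weakly nonlinear gas dynamics. Part I. Numerical results in the inviscid case}, Stud. Appl. Math. 103 (1999), 279--337.

\bibitem{Smoller} J. Smoller, \emph{Shock Waves and Reaction-Diffusion Equations}, 2nd ed., Springer, 1994, Chapters 17--18.

\bibitem{Temple} B. Temple, \emph{Solutions in the large for the nonlinear hyperbolic conservation laws of gas dynamics}, J. Differential Equations 41 (1981), 96--161.

\bibitem{TY96} B. Temple and R. Young, \emph{The large time stability of sound waves}, Comm. Math. Phys. 179 (1996), 417--466.

\bibitem{TY23} B. Temple and R. Young, \emph{The nonlinear theory of sound}, arXiv:2305.15623.

\bibitem{Vaynblat} D. Vaynblat, \emph{The strongly attracting character of large amplitude nonlinear resonant acoustic waves without shocks: a numerical study}, Ph.D. thesis, Massachusetts Institute of Technology, 1996.

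\end{thebibliography}

\end{document}
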